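# Minimal Surfaces of Every Genus in Hyperbolic 4-Space and the HOMFLYPT Polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $L$ be a generic oriented link in the sphere at infinity of $\mathrm H^4$. We prove that $L$ bounds finitely many minimal surfaces of each Euler characteristic, and that a weighted count of all these surfaces equals the full HOMFLYPT polynomial of $L$. A surface contributes the parity of its Morse index, a power of the polynomial of the unknot, and a universal factor for each double point. This proves a corrected form of Fine's conjecture in every genus. The conjecture as originally formulated is false: a generic knot always bounds an even number of minimal surfaces of genus one.*

**Contents.** 1. Introduction. 2. A primer on Plateau's problem in the 4-ball. 3. The weighted degree. 4. The skein relation. 5. The problem at infinity. Appendix.

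## 1. Introduction

Let $\Gamma$ be a generic simple closed curve on the boundary of a convex body in $\mathbb R^3$. Then $\Gamma$ bounds finitely many embedded minimal surfaces of each genus, and their signed count does not depend on $\Gamma$ [TT, Wh2]. The explanation is degree theory: the map sending a surface to its boundary is proper and Fredholm of index zero.

In dimension four the boundary can be knotted, and one may hope that such counts detect the knot. A natural setting is the asymptotic Plateau problem in $\mathrm H^4$, for a link $L\subset S^3=\partial\mathrm H^4$. This is a nonlinear $0$-elliptic boundary value problem. Its linearization has constant indicial roots $-1$ and $2$, and the link is the Dirichlet datum. The linear theory of such problems, due to Mazzeo–Melrose [MM], Mazzeo [Ma1], Mazzeo–Vertman [MV] and Usula [Us], describes the solutions near a given one. Our subject is the global count.

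Building on work of Alexakis–Mazzeo [AM] in $\mathrm H^3$, Fine [Fi] proved that the signed count of minimal *discs* bounded by a generic knot is a knot invariant. Guided by the curve counts of Ekholm–Shende [ES], he proposed that minimal surfaces of all genera should compute the HOMFLYPT polynomial. Schettini Gherardini and Usula [SU] tested this numerically for discs, and formulated the conjecture in two parts. For a generic knot $K$:

1. there are finitely many minimal surfaces of genus $g$ and self-intersection number $d$;
2. their signed count is the coefficient of $z^{2g}a^{2(d+g)}$ in the HOMFLYPT polynomial of $K$.

We prove the first part, disprove the second, and find the formula that replaces it. Normalize the HOMFLYPT polynomial [HOMFLY, PT] by
$$a^{-1}\bar P_{L_+}-a\bar P_{L_-}=z\bar P_{L_0},\qquad \bar P_{\rm unknot}=U:=\frac{a^{-1}-a}{z},$$
and regard it as a function of $a$ and $U$.

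**Theorem** (cf. Theorem 5.3). *For a residual set of links $L\subset S^3$, the following holds. Every minimal surface in $\mathrm H^4$ with ideal boundary $L$ is immersed and nondegenerate, and its self-intersections are transverse double points. There are finitely many such surfaces of each Euler characteristic. As formal series in $U^{-1}$,*
$$\bar P_L=\sum_{\Sigma}(-1)^{\operatorname{ind}\Sigma}\,U^{\chi(\Sigma)}\prod_{p}w(p).\tag{1.1}$$
*The product runs over the double points of $\Sigma$, and a double point of sign $\pm$ has weight*
$$w(p)=a^{\pm2}\,(1-U^{-2})-\sum_{h\ge3}n_h(p)\,U^{-2h-2}.\tag{1.2}$$

The integers $n_h(p)$ depend only on the two tangent planes at $p$. They count the connected minimal surfaces of genus $h$ in the flat ball bounded by the corresponding pair of great circles. We do not compute them for $h\ge3$. They vanish if the Lagrangian catenoids are the only minimal surfaces in $\mathbb R^4$ with two transverse embedded planar ends. To our knowledge this classification is open (cf. [Le, LY]). In any case the $n_h$ do not enter the formula for knots up to genus three.

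For example, write $\bar P_K=U\sum_gP_{2g}(a)z^{2g}$, and let $m(\Sigma)$ be the *unsigned* number of double points. In genus one the theorem reads
$$\sum_{\text{genus }1}(-1)^{\operatorname{ind}\Sigma}a^{2d(\Sigma)}=(a^{-1}-a)^2P_2(a)+\sum_{\text{discs}}(-1)^{\operatorname{ind}\Sigma}\,m(\Sigma)\,a^{2d(\Sigma)}.\tag{1.3}$$
It follows that the number of genus one surfaces is always even (Corollary 5.5). Hence part 2 of the conjecture fails for the trefoil, whatever signs one assigns to the surfaces.

The difficulty in positive genus is that necks can pinch. Fine [Fi, §1.3] identified this obstacle and suggested that it occurs only in codimension two. Formula (1.3) shows otherwise, because the left side jumps whenever a disc acquires a pair of double points. A direct attack would require classifying and gluing necks of all genera. We avoid this in three steps.

1. *Universality of wall-crossing.* We define a Leray–Schauder type degree for a class of problems that is closed under localization. An induction on the number of pinching handles shows that every jump is local and universal. The jumps can therefore be absorbed into weights attached to double points, although at this stage we do not know the weights.
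2. *A product formula.* We pinch the link at the vertex of a convex cone. The monotonicity formula leaves only two possible states in the conical region, so any three tangles satisfy a linear relation. The idea of deducing a skein relation from a two-dimensional space of states is Witten's [Wi].
3. *Normalization.* The unknot, the unlink and the two Hopf links determine both the linear relation and the unknown weights.

The first two steps take place in a compact ball, so (1.1) also holds for the classical Plateau problem in $\mathbb R^4$ (Theorem 4.2). The $0$-elliptic theory enters when we pass to $\mathrm H^4$.

§2 treats compactness, necks and transversality. §3 constructs the degree, and §4 computes it. §5 proves the main theorem and its corollaries. The Appendix deals with branch points. Round Hopf links serve as a guiding example.

### Conventions

Links and surfaces are oriented. Surfaces may be disconnected, and have no closed components. A *minimal surface* is a branched minimal immersion, up to reparametrization, whose boundary parametrizes the link.

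We write $J$ for the Jacobi operator on normal fields, with the sign that makes it bounded below. It acts with Dirichlet conditions, or on $L^2$ when the surface is complete. The *index* is the number of its negative eigenvalues, and a surface is *nondegenerate* if $0$ is not an eigenvalue. The self-intersection number $d$ is the signed number of double points.

Hölder spaces are closures of smooth functions. We fix a large $\ell$ and use links of class $C^{\ell,\alpha}$. Banach manifolds and their maps have a large finite order of differentiability.

## 2. A primer on Plateau's problem in the 4-ball

### 2.1. The moduli space

We use two kinds of metrics on the closed ball $B^4$, and call both *convex*:

1. the metrics $g_\kappa=4|dX|^2/(1-\kappa|X|^2)^2$ with $0\le\kappa<1$, and their constant multiples;
2. flat metrics given by smooth convex bodies in $\mathbb R^4$ whose boundary has at most one zero principal curvature at each point.

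Metrics always vary in smooth finite-dimensional families. Any convex metric can be joined to $g_0$ through convex metrics. In the second case one interpolates the gauge functions.

Fix an integer $\chi_0$. Let $\mathcal M$ be the set of pairs $(g,\Sigma)$, where $\Sigma$ is a compact $g$-minimal surface with $\chi(\Sigma)\ge\chi_0$, bounded by a link in $S^3$. Put $\Pi(g,\Sigma)=(g,\partial\Sigma)$. A sequence converges in $\mathcal M$ if its image under $\Pi$ converges and the surfaces converge as varifolds.

**Proposition 2.1.** *The map $\Pi$ is proper. Suppose $\Sigma_i\to\Sigma$. Then the convergence is $C^{\ell,\alpha}$ near the boundary, and smooth wherever $\Sigma$ is embedded. For large $i$ we have $\chi(\Sigma_i)\le\chi(\Sigma)$. If equality holds and $\Sigma$ is immersed, the convergence is smooth on each sheet.*

*Proof.* Let $\partial\Sigma_i=\Gamma_i\to\Gamma$. The linear isoperimetric inequality bounds the areas. Gauss–Bonnet then bounds $\int|A|^2$ and the number of branch points. By the small-curvature estimate [An, Wh3], a subsequence converges smoothly, sheet by sheet, outside a finite set $S$. The limit extends across the interior points of $S$ as a branched minimal surface [Gu].

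Near $q\in S^3$, choose a defining function $F\le0$ of the ball whose Hessian has positive trace on every 2-plane. Let $\varphi$ be supported near $q$ and vanish on $\Gamma_i$. For small $|c|$, the function $F+c\varphi$ is subharmonic on $\Sigma_i$ near $q$, and hence nonpositive. Therefore
$$|F|\ge c\operatorname{dist}(\cdot,\Gamma_i)\quad\text{on }\Sigma_i\text{ near }q,$$
with $c>0$ independent of $i$. So the limit meets $S^3$ only along $\Gamma$, and its tangent cones at $q\in\Gamma$ lie in a wedge that contains no 2-plane.

Since the total curvature is finite, the cross-section of such a cone consists of great circles and of one geodesic arc, which joins the two tangent directions of $\Gamma$. The wedge excludes the circles and forces the arc to have length $\pi$. The cone is thus a half-plane of multiplicity one, and Allard's boundary theorem [Al2] gives convergence near $\Gamma$. Every component of the limit has boundary, so the multiplicity is one everywhere. Allard's interior theorem [Al1] then applies at embedded points.

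In a small ball around a point of $S$, the limit consists of some number $b$ of discs. The corresponding part of $\Sigma_i$ has $b$ boundary circles. Its Euler characteristic is therefore at most $b$, with equality only if it consists of $b$ discs. In that case we apply Allard's theorem to each disc. ∎

This proof is local once area and total curvature are bounded. We use it in that form in §4.

### 2.2. Necks

**Definition 2.2.** A *neck* is a complete connected minimal surface in $\mathbb R^4$, of finite genus, with exactly two ends. The ends are required to be embedded, planar, and asymptotic to transverse oriented planes. We denote by $\mathcal W_h$ the set of pairs of planes $(P_1,P_2)$ arising from necks of genus $h$, and put $\mathcal W=\bigcup_{h\ge0}\mathcal W_h$.

A neck has density $2$ at infinity and is not a cone. By monotonicity it is embedded.

**Lemma 2.3.** *The set $\mathcal W_0$ has codimension two in the space of pairs of planes. Each $\mathcal W_h$ is covered by countably many submanifolds of positive codimension.*

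*Proof.* In genus zero the neck is $X=\operatorname{Re}(A/z+Bz)$, with $A\cdot A=B\cdot B=A\cdot B=0$. The last equation is one complex condition on the planes. These necks are the Lagrangian catenoids [HO].

Let $h\ge1$. A neck is determined, up to translation, by a twice punctured Riemann surface and the principal parts of $X$. Conformality is a real-analytic condition on these data. So necks form countably many analytic manifolds, on each of which the map to pairs of planes has constant rank. We show that this map is nowhere a submersion.

Place the origin at the intersection of the asymptotic affine planes. The $k$-th end is the graph of $D_kx/|x|^2+O(|x|^{-2})$, for some $D_k\in\operatorname{Hom}(P_k,P_k^\perp)$. The Jacobi field of dilations is asymptotic to $2D_kx/|x|^2$. The Jacobi field of a family of necks is $\dot P_kx+O(1)$. Green's formula for these two fields gives
$$\langle\dot P_1,D_1\rangle+\langle\dot P_2,D_2\rangle=0.$$
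It remains to see that $D_1\neq0$.

In a conformal coordinate at the first end, $X=\operatorname{Re}(A/z+Bz)+\text{const}+O(|z|^2)$, with $A\cdot B=0$. If $D_1=0$, then $B\in P_1\otimes\mathbb C$, so $B=\lambda A$. Let $f$ be the projection of $X$ onto $P_1\cong\mathbb C$ along $P_2$. This harmonic function is smooth across the second end, and $f=1/z+\text{const}+\lambda z+O(|z|^2)$ at the first. Hence $\beta=\partial\bar f$ is a holomorphic form that vanishes at $z=0$. By Stokes' theorem, $\int|\beta|^2$ is a multiple of $\beta(0)$. So $\beta=0$, and $f$ is meromorphic of degree one. This contradicts $h\ge1$. ∎

**Lemma 2.4.** *Let $\Sigma_i\to\Sigma$, and let $p$ be a transverse double point of $\Sigma$ with tangent planes $P_1,P_2$. After passing to a subsequence, one of the following holds near $p$:*

1. *the convergence is smooth on each sheet;*
2. *$\Sigma_i$ is connected of some fixed genus $h$, and $(P_1,P_2)\in\mathcal W_h$.*

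*Proof.* Fix small $\varepsilon$ and $r$. Consider the radii $\delta$ for which, about some centre near $p$, the part of $\Sigma_i$ in $\{\delta<|X|<r\}$ consists of two graphs over $P_1,P_2$ with $|u|/|x|+|\nabla u|\le\varepsilon$. Let $\delta_i$ be their infimum. Then $\delta_i\to0$.

The gradient of a harmonic function on an annulus has no logarithmic mode. The usual three-annulus argument therefore gives
$$|x|\,|\nabla^2u|\le C\big((|x|/r)^{1/2}+(\delta/|x|)^{1/2}\big).\tag{2.1}$$
If $\delta_i=0$, the two graphs close up to discs, and the first alternative holds.

Otherwise, dilate by $\delta_i^{-1}$ about a nearly optimal centre. By the interior part of the proof of Proposition 2.1, a subsequence converges to a complete minimal surface $N\subset\mathbb R^4$. By (2.1), $N$ has two ends, whose limiting tangent planes are $P_1$ and $P_2$.

The surface $N$ is not a union of two planes. If it were, we could recentre at their intersection point and, by (2.1), decrease $\delta_i$. Monotonicity now shows that $N$ is connected and embedded, so the convergence to $N$ is smooth. The fluxes of the two ends are opposite, and each is normal to the corresponding plane. By transversality they vanish. Thus the ends are planar, and $N$ is a neck. ∎

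### 2.3. Transversality

A double point is *clean* if it is transverse and its pair of tangent planes is not in $\mathcal W$. It is a *simple tangency* if two conditions hold:

1. the planes meet in exactly a line $\mathbb Re$;
2. $A_1(e,e)-A_2(e,e)$ has a nonzero component normal to $P_1+P_2$, where $A_1,A_2$ are the second fundamental forms.

Simple tangencies persist along a hypersurface in the space of deformations. On one side of it there are two transverse double points of opposite signs, and on the other there are none.

**Definition 2.5.** An immersed surface is *clean* if its only self-intersections are clean double points. It is *almost clean* if it has at most one further double point, which is transverse or a simple tangency. It is *regular* if it is clean and nondegenerate. A link is *regular* if every minimal surface that it bounds is regular.

By White [Wh1], the immersed surfaces of a given topological type form a Banach manifold. On it, $\Pi$ is Fredholm of index zero, and its regular points are the nondegenerate surfaces. We say that a subset of $\mathcal M$ has *codimension at least $k$* if it is covered by countably many Banach manifolds on which $\Pi$ is Fredholm of index at most $-k$.

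**Proposition 2.6.** *The surfaces that are not clean have codimension at least one. Those that are not almost clean have codimension at least two.*

*Proof.* Branched surfaces are treated in the Appendix. Let $\Sigma$ be immersed, and mark finitely many interior points. A linear relation among the jets of all Jacobi fields at these points yields a distribution $W$, with $JW$ supported at the points and with zero Cauchy data on $\partial\Sigma$. By unique continuation, $W$ is supported at the points. So the only relations are those imposed by the equation. In other words, evaluation of 2-jets at distinct points is a submersion onto the 2-jets of minimal surfaces.

Both claims now follow by counting conditions. Tangencies have codimension one. Transverse double points that are not clean have codimension at least one, by Lemma 2.3. Triple points, tangencies that are not simple, and pairs of exceptional double points have codimension at least two. ∎

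Only Cauchy data on one arc in each component are needed here. So it suffices to perturb the link along such arcs.

### 2.4. The guiding example

A *two-sheet link* consists of a metric $g_\kappa$ with $\kappa$ small, and a link $\Gamma$ whose two components are each close to a great circle. A great circle in the flat ball bounds only the flat disc, which is strictly stable. By Proposition 2.1, each component of $\Gamma$ therefore bounds exactly one surface in $\mathcal M$, a strictly stable disc. We denote the union of these two discs by $R(\Gamma)$. Every other surface bounded by $\Gamma$ is connected.

Transverse planes $P_1,P_2$ cut out a *round Hopf link* in the flat ball. By [EWW, Theorem 1.3], the density of a minimal surface at a point is at most that of the cone over its boundary from that point, with equality only for the cone itself. For a round Hopf link the cone density is at most $2$. Hence every connected minimal surface that it bounds is embedded.

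Suppose $(P_1,P_2)\notin\mathcal W_h$. By Lemma 2.4, connected surfaces of genus $h$ cannot converge to the two discs. So $\Pi$ is proper on these surfaces over a neighbourhood of the link, and they are all embedded. We define $n_h(P_1,P_2)$ to be the degree of $\Pi$ there, that is, the sum of $(-1)^{\operatorname{ind}}$ over a nearby regular link. It is locally constant on the complement of $\mathcal W_h$. For a clean double point $p$, we put
$$n(p)=\sum_{h\ge0}n_h(P_1,P_2)\,U^{-2h}.$$
The example continues in §4.2.

## 3. The weighted degree

### 3.1. Coupled problems

We enlarge the class of Plateau problems so that it becomes closed under localization.

**Definition 3.1.** Let $Y$ be a separable Banach space, and let $\mathcal U\subset\mathcal M\times Y$ be an open set lying over a chart of the space of links. A *coupled problem* on $\mathcal U$ is a system
$$\partial\Sigma=T_1(\Sigma,y),\qquad y=T_2(\Sigma,y),\qquad g=g(y).$$
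The metric must depend on finitely many coordinates of $y$. Near each $(\Sigma_0,y_0)$, the map $T=(T_1,T_2)$ must be a compact differentiable function of $y$ and of the normal graph describing $\Sigma$ over a compact part of $\Sigma_0$ where $\Sigma_0$ is embedded. A problem, or a homotopy of problems, is *admissible* if its solution set is compact.

Plateau's problem is the case of constant $T$, and it is admissible by Proposition 2.1. A long path of links can be subdivided into pieces that lie in single charts.

At an immersed solution, the linearization $\mathcal D$ acts on pairs $(v,\eta)$, where $v$ is a normal field and $\eta\in Y$. It is a compact perturbation of
$$\mathcal D_\infty(v,\eta)=\big((J+\lambda)v,\ v|_{\partial\Sigma},\ \eta\big),$$
which is invertible for large $\lambda$. If $\mathcal D$ is invertible, the *sign* of the solution is the Leray–Schauder index of $\mathcal D_\infty^{-1}\mathcal D$. Equivalently, it is the parity of the straight path from $\mathcal D$ to $\mathcal D_\infty$. For Plateau's problem the sign is $(-1)^{\operatorname{ind}\Sigma}$. The same rule orients the solution curves of a homotopy.

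A problem is *regular* if, at every solution, the surface is clean and $\mathcal D$ is invertible. An admissible regular problem has finitely many solutions, by Lemma 2.4.

Since $\Pi$ is proper and $T$ is compact, admissibility survives small perturbations of $T$, on a smaller neighbourhood of the solution set. We now apply Proposition 2.6 and the Sard–Smale theorem. Adding a small generic constant to $T$ makes a problem regular. Adding a small generic path makes a homotopy *generic*, in the following sense: the solutions of each Euler characteristic form a 1-manifold, all are almost clean, and all but countably many are clean.

Put
$$H_+=a^2(U^2-1)+1,\qquad H_-=\sum_{j\ge0}c_j\,U^{2-2j},$$
where the $c_j\in\mathbb Z[a^{\pm2}]$ will be chosen below. A clean double point of sign $\pm$ receives the weight
$$w(p)=U^{-2}\big(H_\pm-n(p)\big).\tag{3.1}$$
The *weight* of a clean surface is $U^{\chi(\Sigma)}\prod_pw(p)$. The *count* $Z$ of an admissible regular problem is the signed sum of the weights of its solutions, discarding powers of $U$ below $U^{\chi_0}$.

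Nearby regular problems have the same count, by Lemma 2.4 and the implicit function theorem. The weights are designed so that a round Hopf link with a clean double point has count $H_\pm$.

### 3.2. Localization

**Lemma 3.2.** *Let $(\Sigma_0,y_0)$ solve a coupled problem. Suppose that $\Sigma_0$ is almost clean, and that every double point other than $p$ is clean. Then there are arbitrarily small $r$ with the following property. Near $(\Sigma_0,y_0)$, the problem is equivalent to a coupled problem for two-sheet links, whose unknown surface is $\Sigma'=\Sigma\cap B_r(p)$. Signs and weights in the two problems differ by a factor that is the same for all solutions.*

*Proof.* We use Schwarz's alternating method. Let $E$ be obtained from $\Sigma_0$ by removing the two discs in $B_{r/2}(p)$. Dirichlet eigenvalues are strictly monotone in the domain, so we may choose $r$ such that $E$ is nondegenerate. We take $r$ so small that the two annuli in $B_r\setminus B_{r/2}$ are strictly stable, and that $B_r$ misses the part of $\Sigma_0$ on which $T$ depends.

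By Lemma 2.4, every surface near $\Sigma_0$ is a normal graph over $E$. This graph is determined by $g$, by $\partial\Sigma$, and by the trace of $\Sigma'$ on $\partial B_{r/2}$. Take $\Sigma'$ and $y'=(\partial\Sigma,y)$ as the unknowns, and add the equation saying that $\partial\Sigma'$ is the trace of the graph on $\partial B_r$. By interior regularity, this trace is a compact function of the data. We have thus obtained a coupled problem. Conversely, for any of its solutions the two pieces agree on the annuli, by strict stability, and glue to a minimal surface.

The factor relating the weights comes from the Euler characteristic of $E$ and from its double points. It is constant to the order considered.

To compare signs, keep the normal fields on $\Sigma'$ and on $E$ as separate unknowns, with Dirichlet matching on both boundaries of the annuli. The Mayer–Vietoris sequence identifies the kernel and cokernel of this system with those of $\mathcal D$. The identification persists along the path to $\mathcal D_\infty$, because $J+\lambda$ is invertible on the annuli for all $\lambda\ge0$. For large $\lambda$ the coupling between the two pieces is small, and can be switched off through invertible operators. So the system has the same sign as $\mathcal D$. Eliminating the field on $E$ multiplies the sign by $(-1)^{\operatorname{ind}E}$, whatever the topology of $\Sigma'$. ∎

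The lemma applies equally to homotopies, with the parameter included in $y$.

### 3.3. Invariance

**Theorem 3.3.** *The coefficients $c_j$ can be chosen so that, for every $\chi_0$, the two ends of an admissible homotopy between regular problems have the same count.*

*Proof.* We may assume that $\chi_0$ has the parity of the number of boundary components. Say that a problem has *depth at most $j$* if all its solutions satisfy $\chi\le\chi_0+2j$. Its count then involves only $c_0,\dots,c_j$.

Suppose that $c_0,\dots,c_{j-1}$ have been chosen so that the theorem holds in depth less than $j$. This is vacuous for $j=0$. Every admissible problem of depth less than $j$ then has a homotopy invariant count, defined by perturbation.

Consider a generic homotopy of depth at most $j$, with parameter $t\in[0,1]$, extended constantly outside this interval. Call a solution *top* if $\chi=\chi_0+2j$, and *lower* otherwise. By Proposition 2.1, the top solutions form a compact oriented 1-manifold $\mathcal C$. Lower solutions can accumulate on $\mathcal C$, but not at its clean points.

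Cut $\mathcal C$ at clean points into short arcs $\mathcal C_\alpha$. An arc that lies close enough to a clean point has constant weight and no lower solutions nearby, so it can be ignored. Each remaining arc lies in a neighbourhood to which Lemma 3.2 applies.

**Step 1: the flux.** In the localized problem, put
$$\rho=\|\Sigma'-R(\partial\Sigma')\|^2,$$
using the $L^2$ norm of the difference of the graphs on a boundary collar. By unique continuation, $\rho$ vanishes exactly when $\Sigma'$ is the pair of discs.

Choose small neighbourhoods $\mathcal U_\alpha$ with $\overline{\mathcal U_\alpha}\cap\mathcal C=\mathcal C_\alpha$, whose boundaries meet $\mathcal C$ only at the endpoints of $\mathcal C_\alpha$. These endpoints are clean. So, for small $\rho_0$, the lower solutions in $\mathcal U_\alpha$ with $\rho\le2\rho_0$ stay away from $\partial\mathcal U_\alpha$, from the corresponding sets for other arcs, and from $t=0,1$.

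Now regard $t$ as an unknown, and add the equation $\rho=\rho_0$. This is an admissible problem on $\mathcal U_\alpha$ of depth less than $j$. We call its count the *flux* $\Phi_\alpha$. With one universal sign convention for the added equation, we claim that
$$Z_{\rm lower}(1)-Z_{\rm lower}(0)=\sum_\alpha\Phi_\alpha.\tag{3.2}$$

To see this, let $\zeta(\rho)$ equal $1$ for $\rho\le\rho_0/2$ and $0$ for $\rho\ge2\rho_0$. Extend it by zero to the lower solutions outside the $\mathcal U_\alpha$. On lower solutions, impose the equation
$$t=s+2\zeta(\rho),\qquad s\in[0,1].$$
This is an admissible homotopy of depth less than $j$, since no lower solution with $t\ge1$ lies near $\mathcal C$. At $s=1$ its count is $Z_{\rm lower}(1)$. At $s=0$ it is $Z_{\rm lower}(0)$ plus the count of the solutions of $2\zeta(\rho)-t=0$ near the arcs. The linear homotopy from $2\zeta(\rho)-t$ to $\rho_0-\rho$ has no zeros at $\rho=\rho_0/2$ or $\rho=2\rho_0$. This proves (3.2).

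**Step 2: reduction to two-sheet links.** Along $\mathcal C_\alpha$, the boundary $\partial\Sigma'$ traces a path $\gamma_\alpha$ of two-sheet links. Deform the localized map $T(\Sigma',y')$ linearly to $T(R(\partial\Sigma'),y')$. Top solutions are unchanged. As $\rho_0\to0$, solutions with $\rho=\rho_0$ can accumulate only at points of $\mathcal C_\alpha$ that are not clean. So the deformation is admissible for small $\rho_0$, and it preserves $\Phi_\alpha$.

After the deformation, the equations say precisely that $(\partial\Sigma',y')$ lies on the transversally cut out arc $\mathcal C_\alpha$. The solution set, with its orientation, is therefore that of Plateau's problem along $\gamma_\alpha$.

For a two-sheet link $\Gamma$ with $R(\Gamma)$ clean, let $Z(\Gamma)$ be the weight of $R(\Gamma)$ plus the count of the connected surfaces, down to the power $U^{2-2j}$. The second term is defined by the induction hypothesis. Apply (3.2) to the path $\gamma_\alpha$, and add the change in the weight of the top solution along each arc. We obtain
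$$Z(1)-Z(0)=\sum_\alpha e_\alpha\,\big(Z(\gamma_\alpha(1))-Z(\gamma_\alpha(0))\big),\tag{3.3}$$
where $e_\alpha$ is the constant factor from Lemma 3.2.

It therefore suffices to prove the following. Take two minimal germs meeting in a transverse double point or a simple tangency, and let $\Gamma_r$ be the rescaled link they cut out on $\partial B_r$. Then, for small $r$, the function $Z$ takes only one value near $\Gamma_r$.

**Step 3: transverse double points.** Here $\Gamma_r$ is close to a round Hopf link. Near such a link, $R(\Gamma)$ has exactly one double point. The pair of tangent planes at that point is a submersive function of $\Gamma$, and round links form a section of this submersion.

So any nearby $\Gamma$ with $R(\Gamma)$ clean can be joined to a round link through links with the same pair of planes. No connected surfaces degenerate along this path, by Lemma 2.4. By the induction hypothesis and (3.1), we get $Z(\Gamma)=H_\pm$.

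In view of (3.3), the theorem now holds in depth $j$ for generic homotopies whose top solutions have no tangencies. This is true for any choice of $c_j$.

**Step 4: simple tangencies.** Near $\Gamma_r$, the links for which $R(\Gamma)$ has a tangency form a hypersurface. By Step 3, $Z$ is constant on each side. Let $Z^{(2)}$ be its value on the side with two double points, and $Z^{(0)}$ its value on the other side.

The jump $Z^{(2)}-Z^{(0)}$ is locally constant along the hypersurface. It is therefore independent of small $r$, and locally constant as a function of the pair of germs.

We claim that the space of such pairs is connected. Small minimal graphs are parametrized by their boundary values, and the 2-jet is a submersive function of these. So it suffices to connect the 2-jets. In a positive orthonormal frame we can write
$$P_1=e_1\wedge e_2,\qquad P_2=e_1\wedge(\cos\phi\,e_2+\sin\phi\,e_3),\qquad 0<\phi<\pi.$$
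Reversing all four vectors preserves these expressions. We may thus assume that
$$\langle A_1(e_1,e_1)-A_2(e_1,e_1),e_4\rangle>0.$$
These data form a connected set, which proves the claim.

The jump is therefore universal. By the induction hypothesis it has the form $b\,U^{2-2j}$, with $b\in\mathbb Z[a^{\pm2}]$. Increasing $c_j$ by $c$ changes $b$ by $a^2c$, through the term $U^2w_+w_-$ in $Z^{(2)}$. It does not affect the connected surfaces at this order. So there is a unique $c_j$ for which $b=0$. This completes the induction. ∎

Letting $\chi_0\to-\infty$, we obtain a series
$$Z(L)\in\mathbb Z[a^{\pm2}]((U^{-1})).$$
It depends only on the isotopy class of $L$, and can be computed from any regular representative in any convex metric.

## 4. The skein relation

### 4.1. A product formula

Let $C=\{X_4\ge|(X_1,X_2,X_3)|\}\subset\mathbb R^4$. Choose four rays in $\partial C$ through the vertices of a regular tetrahedron in $\{X_4=1\}$. Orient two of them inward and two outward. There are two ways, $s=1,2$, of matching inward with outward rays. Each gives a pair $S_s$ of flat sectors that meet only at the vertex. All four sectors have the same angle $\vartheta<\pi$.

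Let $\Omega_{\rm in}\subset C$ be obtained by smoothing the vertex, so that it agrees with $C$ outside the unit ball. Let $\Omega_{\rm out}\subset C$ be a convex body that agrees with $C$ in the unit ball and is smooth away from the vertex. We choose both boundaries to have at most one zero principal curvature at each smooth point.

An *inner tangle* $\tau\subset\partial\Omega_{\rm in}$ coincides with the four rays outside the unit ball. An *outer tangle* $\sigma\subset\partial\Omega_{\rm out}$ coincides with them inside it. For small $r$, the tangles $\sigma$ and $r\tau$ glue to a link $\sigma\cup_r\tau$ on the boundary of the convex body $\Omega_{\rm out}\cap r\Omega_{\rm in}$.

**Proposition 4.1.** *For generic $\sigma$ and $\tau$ there are series $A_s(\sigma)$ and $B_s(\tau)$, each depending only on the indicated tangle, such that*
$$Z(\sigma\cup_r\tau)=U^{-2}\big(A_1(\sigma)B_1(\tau)+A_2(\sigma)B_2(\tau)\big).$$

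*Proof.* **The conical region.** Let $r_i\to0$, and let $\Sigma_i$ be minimal surfaces bounded by $\sigma\cup_{r_i}\tau$, with $\chi\ge\chi_0$. Their total curvatures are bounded, by Gauss–Bonnet. In the monotonicity formula centred at the vertex, the boundary term vanishes along the rays. For $r_i\le\varrho\le1$ this gives
$$\frac{d}{d\varrho}\,\frac{\operatorname{Area}(\Sigma_i\cap B_\varrho)}{\varrho^2}\ge-C\,\frac{r_i^2}{\varrho^3}.$$
So the area ratios are bounded on this range of scales.

Choose scales $\varrho_i$ with $r_i\ll\varrho_i\ll1$. By the proof of Proposition 2.1, a subsequence of $\varrho_i^{-1}\Sigma_i$ converges to a minimal surface in $C$ bounded by the four rays. Consider its tangent cones at the vertex and at infinity. Their cross-sections are unions of geodesic arcs in a small convex cap, and each ray provides exactly one endpoint. So each tangent cone is $S_1$ or $S_2$.

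These two cones have *the same density*. By monotonicity, the limit is itself a cone, and hence equals $S_1$ or $S_2$.

It follows that, for a large fixed $R$ and large $i$, the part of $\Sigma_i$ in $\{Rr_i<|X|<1/R\}$ is a small graph over a single $S_s$. The Dirichlet Laplacian on a sector has indicial roots $\pm k\pi/\vartheta$ with $k\ge1$, and none of these lies in $[-1,1]$. By the three-annulus argument, $|u|/|X|$ decays at a power rate towards the middle of this region. In particular, the region contains no double points.

**The two pieces.** A subsequence of $\Sigma_i$ therefore converges to an *outer surface*, bounded by $\sigma$ and asymptotic to $S_s$ at the vertex. Likewise $r_i^{-1}\Sigma_i$ converges to an *inner surface*, bounded by $\tau$ and asymptotic to $S_s$ at infinity. The same estimates show that the outer and inner surfaces with Euler characteristic bounded below form compact sets.

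On the ends, use scale-invariant Hölder norms with weight $|X|$. The Jacobi operator is then Fredholm of index zero, and its kernel consists of fields of finite energy. Proposition 2.6 applies with perturbations supported on compact arcs of the tangles. So, for generic $\sigma$ and $\tau$, all outer and inner surfaces are regular, and there are finitely many of each Euler characteristic.

Define $A_s(\sigma)$ and $B_s(\tau)$ as the sums of $(-1)^{\operatorname{ind}}U^\chi\prod w(p)$ over the outer and inner surfaces of type $s$, respectively.

**Gluing.** Patch an outer and an inner surface of the same type along $S_s$. In the above norms, the mean curvature of the result tends to zero with $r$.

Its Jacobi operator is uniformly invertible. Otherwise a blow-up would produce a nonzero $O(|X|)$ Jacobi field, vanishing on the boundary, on the outer surface, on the inner surface, or on a sector. None of these exists. The implicit function theorem gives exactly one nearby minimal surface. By the first part of the proof and Lemma 2.4, every solution with $\chi\ge\chi_0$ arises in this way when $r$ is small.

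To compute the index, use the conformal metric in which the sectors become strips. The second variation is unchanged. On the long strips, the Jacobi operator is asymptotic to the Dirichlet Laplacian, which is bounded below by $(\pi/\vartheta)^2$. Hence the index is the sum of the two indices.

The double points are those of the two pieces, and the Euler characteristic is the sum minus $2$. This proves the formula down to $U^{\chi_0}$. The left side does not depend on $r$, and $\chi_0$ is arbitrary. ∎

### 4.2. The guiding example (continued)

**Theorem 4.2.** *We have $Z(L)=\bar P_L$ for every link, and $H_-=a^{-2}(U^2-1)+1$.*

*Proof.* Fix generic inner tangles $\tau_+,\tau_-,\tau_0$ representing the two crossings and their oriented resolution. The three vectors $(B_1(\tau),B_2(\tau))$ lie in a two-dimensional space over the field $\mathbb Q(a)((U^{-1}))$. So there are $b_+,b_-,b_0$, not all zero, such that
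$$b_+Z(L_+)+b_-Z(L_-)+b_0Z(L_0)=0$$
for every skein triple.

A great circle bounds only the flat disc, so $Z(\text{unknot})=U$. Two tiny round circles near antipodal points bound no connected surface. Indeed, such a surface would have small area by the isoperimetric inequality, and area bounded below by monotonicity. So the two-component unlink has $Z=U^2$. The Hopf links have $Z=H_\pm$.

The three skein triples formed from these links give
$$b_++b_-+b_0U=0,$$
$$b_+H_++b_-U^2+b_0U=0,$$
$$b_+U^2+b_-H_-+b_0U=0.$$
If $b_+=0$, the first two equations force $b_-=b_0=0$. So we may take $b_+=1$. Since $H_+=a^2(U^2-1)+1$, they then give $b_-=-a^2$ and $b_0=(a^2-1)/U$. Thus
$$a^{-1}Z(L_+)-aZ(L_-)=\frac{a^{-1}-a}{U}\,Z(L_0).$$
This relation and the value on the unknot characterize $\bar P$. The third equation gives $H_-$. ∎

The weights (3.1) are therefore
$$w(p)=a^{\pm2}(1-U^{-2})+\big(1-n(p)\big)U^{-2}.\tag{4.1}$$
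To obtain (1.2), we need the first three coefficients of $n$.

### 4.3. The weights in low genus

Identify the Grassmannian of oriented planes with $S^2\times S^2$. The two components $G_\pm$ of the Gauss map of a minimal surface in $\mathbb R^4$ are holomorphic, for suitable orientations of the spheres. If they have degrees $k_\pm$, then $-\int K=2\pi(k_++k_-)$, and the integral of the normal curvature is $\pm2\pi(k_+-k_-)$ [HO].

**Proposition 4.3.** *We have $n_0=1$ and $n_1=n_2=0$. Moreover, $n_h=0$ whenever $h\ge1$ and $\mathcal W_h$ is empty.*

*Proof.* Suppose that $h\ge1$ and $\mathcal W_h=\emptyset$. Then $n_h$ is constant on the connected set of positively intersecting pairs. We evaluate it on a pair of complex lines.

A minimal surface bounded by their Hopf link has area $\frac12\oint X\cdot\nu\le2\pi$. The Kähler form shows that its area is at least $2\pi$, with equality only for a complex curve. The product of the linear equations of the two lines vanishes on the boundary of this curve, and hence on all of it. So the curve is the pair of discs, and $n_h=0$. Negative pairs follow by reflection.

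Next we show that $\mathcal W_1$ and $\mathcal W_2$ are empty. (For $h=1$, compare Lamm–Schätzle [LS].) A neck of genus $h$ has $k_++k_-=2h+2$. It is embedded and its ends link once, so $|k_+-k_-|=2$. One Gauss map therefore has degree $h$. This is impossible for $h=1$.

For $h=2$, this Gauss map is the hyperelliptic projection. It is ramified at the planar ends $q_1,q_2$, which are therefore Weierstrass points. Write $\partial X=\psi_+\otimes\psi_-$, where $\psi_\pm$ are pairs of sections defining $G_\pm$. The product of their line bundles is $K(2q_1+2q_2)\cong K^3$, where $K$ is now the canonical bundle. So these line bundles are $K$ and $K^2$.

In genus two, $H^0(K^2)=\operatorname{Sym}^2H^0(K)$. It follows that $\partial X$ is odd under the hyperelliptic involution. The other four Weierstrass points then have the same image, contradicting embeddedness.

Finally, $n_0$ is constant, because $\mathcal W_0$ has codimension two. Consider Step 4 of the proof of Theorem 3.3, in the flat ball. Let $N^{(2)}$ and $N^{(0)}$ be the sums of $(-1)^{\operatorname{ind}}a^{2d}$ over the annuli on the two sides. By (4.1), the coefficient of $U^0$ in the identity $Z^{(2)}=Z^{(0)}$ gives
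$$N^{(2)}-N^{(0)}=2-(1-n_0)(a^2+a^{-2}).$$
By (3.2), the left side counts annuli close to the two tangent discs. It suffices to show that these all have $d=0$.

The planes $P_1,P_2$ meet in exactly a line, so they are distinct in each factor of $S^2\times S^2$. Thus $G_\pm$ sends the two boundary circles of such an annulus to short curves near two distinct points. Since the annulus is connected, $G_\pm$ covers the rest of the sphere $k_\pm\ge1$ times. The boundary curves are nearly great circles, so Gauss–Bonnet gives $k_++k_-=2$. Hence $k_+=k_-$, and the normal Euler number relative to the flat framings is zero.

This Euler number plus $2d$ equals twice the linking number of the two boundary circles, which is zero. So $d=0$, and $n_0=1$. ∎

## 5. The problem at infinity

We identify $\mathrm H^4$ with the open ball carrying the metric $g_1$, and put $x=1-|X|$. A minimal surface has *ideal boundary* $L$ if it extends to a compact surface with boundary $L$, which near $L$ is $C^1$, embedded and transverse to $S^3$. In this section links are smooth. Such surfaces are then smooth up to the boundary and meet it orthogonally [Li, MK].

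The Jacobi operator is $0$-elliptic, with indicial roots $-1$ and $2$. Its essential spectrum starts at $9/4$, so the index is finite. Definition 2.5 thus makes sense in $\mathrm H^4$.

### 5.1. A uniform collar

**Lemma 5.1.** *Given $L_0$ and $\varepsilon>0$, there are $x_0>0$, $\kappa_0<1$ and a neighbourhood of $L_0$ with the following property. Let $\kappa\in[\kappa_0,1]$, and let $L$ lie in this neighbourhood. In $\{x\le x_0\}$, every $g_\kappa$-minimal surface bounded by $L$ is a normal graph over the radial cone on $L$, with $g_\kappa$-norm less than $\varepsilon$ in $C^{\ell,\alpha}$.*

*Proof.* Take $\kappa_i\to1$, links $L_i\to L_0$, surfaces $\Sigma_i$, and points $p_i$ on the cones with $x(p_i)\to0$. Up to a constant factor tending to one, $g_{\kappa_i}$ is the metric of $\mathrm H^4$ or of a large ball in it. Move $p_i$ to a fixed point by an isometry. A subsequence of the cones converges to a totally geodesic plane, or to a horodisc in such a plane. Call the limit $D$.

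By the maximum principle, $\Sigma_i$ avoids every half-space whose ideal boundary is a small round ball disjoint from $L_i$. Using balls tangent to $L_i$, we see that $\Sigma_i$ stays within distance $o(1)$ of the cone. In particular, the limit set of the $\Sigma_i$ lies in $D$.

Seen from an interior point of $D$, the radial projection of $\partial\Sigma_i$ has length tending to $2\pi$. Indeed, in the rescaled half-space model the link converges locally to a line, and the part at Euclidean distance greater than $R$ contributes $O(1/R)$. The cone comparison for minimal surfaces in $\mathrm H^4$ [CG] bounds the area ratios of $\Sigma_i$ by this length divided by $2\pi$. When $\kappa_i=1$, we apply it to an exhaustion of $\Sigma_i$.

By the constancy theorem, the limit varifold is $D$ with a constant multiplicity, which is at most one. The surface $\Sigma_i$ has the same boundary as the cone, so it meets every normal plane of the cone near $p_i$. The multiplicity is therefore one. Allard's interior and boundary theorems, together with Schauder estimates, give convergence in $C^{\ell,\alpha}$. As the sequences were arbitrary, the lemma follows. ∎

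For small $x_0$, the part of the cone in $\{x\le x_0\}$ is nearly totally geodesic. The linearized minimal surface operator there is close to $\nabla^*\nabla+2$. It is uniformly invertible on unweighted Hölder spaces, with Dirichlet conditions, for all $\kappa\in[\kappa_0,1]$.

So small Dirichlet data on $\{x=x_0\}$ determine a unique small minimal collar bounded by $L$. It depends differentiably on the data and on $L$. On compact sets, the collar and its derivatives with respect to the data are continuous in $\kappa$, including at $\kappa=1$. When $\kappa=1$, the maximum principle shows that the graph function is $O(x)$, so the collar is $C^1$ up to $S^3$.

We now proceed as in Lemma 3.2, with the collar in place of $E$. For a surface $\Sigma'$ in the ball $\{x\ge x_0/2\}$, take its trace on $\{x=x_0\}$ and solve for the collar. Let $T_{\kappa,L}(\Sigma')$ be the trace of that collar on $\{x=x_0/2\}$. By Lemma 5.1, the minimal surfaces bounded by $L$ correspond exactly to the solutions of the admissible coupled problem
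$$\partial\Sigma'=T_{\kappa,L}(\Sigma').\tag{5.1}$$

The collar is strictly stable, so the sign of a regular solution is $(-1)^{\operatorname{ind}\Sigma}$. The proof in Lemma 3.2 applies also at $\kappa=1$, because $J+\lambda$ is Fredholm for all $\lambda\ge0$.

### 5.2. Genericity

**Lemma 5.2.** *At a solution of (5.1) with $\kappa=1$, the derivative of $T_{1,L}$ with respect to $L$ has dense range.*

*Proof.* A normal variation $\xi$ of $L$ produces a Jacobi field $V$ on the collar. It vanishes on $\{x=x_0\}$, and its coefficient of $x^{-1}$ is a fixed nonzero multiple of $\xi$. The derivative in question is the trace of $V$ on $\{x=x_0/2\}$.

Suppose that a distribution $\mu$ on these circles annihilates every such trace. Let $W$ be the decaying solution of $JW=\mu$ that vanishes on $\{x=x_0\}$. By the $0$-elliptic regularity theory [Ma1; Us, §3], $W$ has a polyhomogeneous expansion $W\sim x^2W_2+\cdots$, all of whose terms are determined by $W_2$.

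Green's formula shows that $\langle\mu,V\rangle$ is a nonzero multiple of $\int_L\langle\xi,W_2\rangle$. Hence $W_2=0$, and $W$ vanishes to infinite order at $L$. Mazzeo's unique continuation theorem at infinity [Ma2] gives $W=0$ on $\{x<x_0/2\}$.

Being a single layer potential, $W$ has the same trace on both sides of $\{x=x_0/2\}$. It therefore solves the homogeneous Dirichlet problem on $\{x_0/2<x<x_0\}$, and vanishes there too. So $\mu=0$. ∎

### 5.3. Proof of the main theorem

**Theorem 5.3.** *The links that are regular in $\mathrm H^4$ form a residual set in the $C^\infty$ topology. A regular link is the ideal boundary of finitely many minimal surfaces of each Euler characteristic, and satisfies (1.1) with the weights (1.2).*

*Proof.* Fix $\chi_0$, and work near a link $L_0$. Consider (5.1) at $\kappa=1$, with $L$ as an additional unknown. Restrict it to the manifold of immersed surfaces of a given type, or to one of the manifolds covering the surfaces that are not clean.

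For fixed $L$, the linearization has closed range of finite codimension. By Lemma 5.2, it becomes surjective after we add finitely many variations of $L$. The Sard–Smale theorem and Proposition 2.6 then show that (5.1) is regular for a residual set of $L$. Intersecting over all $\chi_0$ proves the first claim.

Let $L$ be regular. Then (5.1) at $\kappa=1$ is admissible and regular, so it has finitely many solutions with $\chi\ge\chi_0$. Its count equals that of every nearby regular problem. In particular, it equals the count for $\kappa<1$ close to $1$, after a small generic perturbation of $L$.

For such $\kappa$, problem (5.1) is Plateau's problem for the convex metric $g_\kappa$. Its count is $\bar P_L$, by Theorem 4.2. Since $\chi_0$ is arbitrary, (1.1) follows. The weights are given by (4.1) and Proposition 4.3. ∎

### 5.4. Corollaries

**Corollary 5.4.** *Let $K$ be a regular knot, and let $g\le3$. Write $\gamma(\Sigma)$ for the genus of $\Sigma$. Then*
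$$(a^{-1}-a)^{2g}P_{2g}(a)=\sum_{\gamma(\Sigma)\le g}(-1)^{\operatorname{ind}\Sigma+g-\gamma(\Sigma)}\binom{m(\Sigma)}{g-\gamma(\Sigma)}\,a^{2d(\Sigma)}.$$

*Proof.* Compare the coefficients of $U^{1-2g}$ in (1.1). The terms containing $n_h$ first contribute to the coefficient of $U^{-7}$. ∎

The case $g=1$ is (1.3). It shows that the signed count of genus one surfaces changes by $\pm2a^{2d}$ when a disc of self-intersection number $d$ acquires a pair of double points.

**Corollary 5.5.** *Every regular knot bounds an even number of minimal surfaces of genus one in $\mathrm H^4$. A regular right-handed trefoil bounds an odd number with $d=0$, and an odd number with $d=2$.*

*Proof.* Every disc satisfies $m\equiv d\pmod2$. By Corollary 5.4 with $g=0$, the last sum in (1.3) is therefore congruent to $\frac a2P_0'(a)$. So the generating function of the genus one surfaces is congruent modulo $2$ to
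$$(a^{-2}+a^2)P_2(a)+\tfrac a2P_0'(a).$$
Every knot has $P_0'(1)=0$ [Ka], and the first claim follows by setting $a=1$. For the trefoil, $P_0=2a^2-a^4$ and $P_2=a^2$. The generating function is then congruent to $1+a^4$. ∎

Part 2 of Fine's conjecture predicts that the number of genus one surfaces is congruent to $P_2(1)$ modulo $2$. For the trefoil $P_2(1)=1$, so the prediction fails. We have not compared our signs with the orientations constructed in [Fi], but this conclusion is independent of signs.

## Appendix: branch points

We complete the proof of Proposition 2.6 by showing that branched surfaces have codimension at least two. For discs in Euclidean space, this is the index theorem of Böhme–Tromba [BT].

Let $\Sigma_0$ have branch points of orders $m_1,\dots,m_k$, with $k\ge1$. As in Lemma 3.2, describe the nearby surfaces with the same branching as $k$ small branched discs, matched to a graph over a nondegenerate exterior piece. The matching equations are compact perturbations of Dirichlet conditions. They are cut out transversally when the link varies, by unique continuation. So it suffices to show that small discs with one branch point of order $m$ form a manifold on which the boundary map has index $2-4m$.

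After rescaling, the metric is almost flat, and the disc is close to
$$u_0(z)=(z^{m+1},0)\in\mathbb C\times\mathbb C.$$
Parametrize nearby harmonic maps $u$ by their boundary values $\gamma\circ\varphi$. Here $\gamma$ is a $C^{\ell,\alpha}$ normal graph in $S^3$ over the $(m+1)$-fold great circle, and $\varphi$ is a $C^{2,\alpha}$ diffeomorphism of the circle.

Impose $\partial_z^iu(0)=0$ for $1\le i\le m$. The Hopf differential is then $z^{2m}$ times a holomorphic function, which we also require to vanish. Surjectivity is an open condition and the index is locally constant, so we may compute at $u_0$ in the flat metric.

A variation of $\varphi$ gives a harmonic map $(f,0)$, with $f=iz^{m+1}\psi$ on the circle and $\psi$ real. For this component, the linearized equations prescribe exactly the Fourier coefficients $\psi_{-n}$ with $n\ge1$ and $n\ne m+1$. They are therefore surjective, with a three-dimensional kernel. One of these dimensions comes from rotations of the domain.

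A variation of $\gamma$ gives an arbitrary harmonic map $(0,v)$. The equations impose $4m$ independent real conditions on it. The index is thus $3-1-4m$, and the total index is
$$\sum_i(2-4m_i)\le-2.\qquad∎$$
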